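\documentclass[reqno]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lproblem}{Problem}
\renewcommand{\thelproblem}{\Alph{lproblem}}
\setlist[enumerate]{label={\rm\textbf{(\roman*)}}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ff}{\mathrm{F}_{4(-20)}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
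\DeclareMathOperator{\dv}{div}

\title{Cotlar identities and rigidity\\ for groups acting on dendrites}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Duchesne and Monod proved that a lattice in a simple group of higher rank, acting by homeomorphisms on a dendrite, preserves a point or a pair of points. We prove the same for the remaining lattices with property (T), those of $\Sp(n,1)$, $n\geq2$, and of $\Ff$. The proof turns the Cotlar identity that Gonz\'alez-P\'erez, Parcet and Xia attached to uniquely arcwise connected spaces into a Bochner formula which needs no invariant metric on the target. The same method shows that every non-elementary action of a K\"ahler group on a dendrite factors, on its minimal set, through a Riemann surface, and that groups satisfying \.Zuk's criterion $\lambda_1>1/2$ have only elementary actions. The constant $1/2$ is sharp.
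\end{abstract}

\section*{Introduction}

In 1946, Bochner showed that integration by parts can force harmonic objects to be parallel \cite{Boc}. In its simplest form, his formula says that a harmonic $1$-form $\alpha$ on a closed manifold $N$ satisfies
\begin{equation}\tag{Bochner}
\int_N |\nabla\alpha|^2+\mathrm{Ric}(\alpha,\alpha)=0.
\end{equation}
Matsushima, Siu and Corlette found variants that remain useful in nonpositive curvature when the holonomy is special \cite{Mat,Siu,Cor}. Gromov and Schoen applied them to harmonic maps into trees and buildings \cite{GS}. In all of these works the group acts on the target by isometries, since a metric is needed to write down an energy.

Cotlar's identity for the Hilbert transform \cite{Cot} involves no metric. At the level of symbols it is the relation
\begin{equation}\tag{Classical Cotlar}\label{eq:classical}
\sgn(a-b)\sgn(a-c)+\sgn(b-c)\sgn(b-a)+\sgn(c-a)\sgn(c-b)=1
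\end{equation}
between three distinct real numbers. Mei and Ricard found a version for free products \cite{MR}. Gonz\'alez-P\'erez, Parcet and Xia \cite{GPX} then traced both identities to the uniqueness of arcs, and so obtained $L_p$-bounded multipliers from purely topological actions on tree-like spaces. Our aim is to use their observation for a different purpose. We show that it supplies an energy, and a Bochner formula, invariant under all homeomorphisms of such a space.

\textbf{Groups acting on dendrites.}
A \emph{dendrite} is a compact, connected, locally connected metrizable space $D$ in which any two points $a,b$ are joined by a unique arc $[a,b]$, with $[a,a]=\{a\}$. All actions will be by homeomorphisms. An action is \emph{elementary} if it preserves a point or a pair of points.

Groups with Kazhdan's property (T) have fixed points when they act isometrically on trees \cite{BHV}, but an action on a dendrite need not come from an isometric one. Duchesne and Monod proved that lattices in simple algebraic groups of rank at least two have only elementary actions on dendrites, and asked for a Kazhdan group with a non-elementary action \cite[Theorem 1.1 and Problem 1.2]{DM}. Their theorem leaves out the Kazhdan lattices of rank one. Its proof rests on the vanishing of second bounded cohomology with unitary coefficients, which fails for lattices of rank one and for all non-elementary hyperbolic groups \cite{MS}. These groups even act non-elementarily on quasi-trees \cite{Bal}, so the coarse geometry of trees gives no obstruction either.

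\textbf{Cotlar identities and curvature.}
Let $\B_p$ be the set of components of $D\setminus\{p\}$, which we call the \emph{branches} at $p$. Define $m_p:D\to\ell_2(\B_p)$ by $m_p(z)=\delta_B$ for $z\in B$ and $m_p(p)=0$. The identity of \cite[Theorem B]{GPX}, written without reference to a group, is
\begin{equation}\tag{Cotlar}\label{eq:Cotlar}
\big(m_p(z)-m_p(q)\big)\otimes\big(m_q(z)-m_q(p)\big)=0,\qquad p\neq q,\ z\in D.
\end{equation}
It holds because $p\in[z,q]$ and $q\in[z,p]$ together imply $p=q$.

Let $\M$ be the Banach space of finite real Borel measures on $D$, and let $\M_0$ be the subspace of measures of total mass zero. Integrating the symbol $m_p$ gives the transform
\[
H_pu=\int m_p\,du=\big(u(B)\big)_{B\in\B_p},\qquad u\in\M.
\]
Put $k(a,b\,|\,c,d)=1$ if $[a,b]\cap[c,d]=\emptyset$ and $k(a,b\,|\,c,d)=0$ otherwise, and set
\[
R(a,b,c,d)=k(a,c\,|\,b,d)-k(a,d\,|\,b,c).
\]
By integration, $R$ defines a bounded $4$-linear form on $\M$, invariant under every homeomorphism of $D$. In exterior squares we use the inner product $\langle x\wedge y,z\wedge w\rangle=\langle x,z\rangle\langle y,w\rangle-\langle x,w\rangle\langle y,z\rangle$.

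\begin{ltheorem}\label{thm:A}
The form $R$ has the symmetries of a Riemannian curvature tensor, and the following hold.
\begin{enumerate}
\item If $\mu,\nu\in\Prob(D)$ and $u\in\M_0$, then $R(\mu,u,\nu,u)\geq0$. The inequality is strict when $u\neq0$ and $u\ll\nu$.
\item If $u_1,\dots,u_4\in\M_0$, then
\[
R(u_1,u_2,u_3,u_4)=-\sum_{p\in D}\big\langle H_pu_1\wedge H_pu_2,\,H_pu_3\wedge H_pu_4\big\rangle,
\]
and the sum converges absolutely.
\end{enumerate}
\end{ltheorem}

By (i), the formula
\[
\langle u,v\rangle_\nu=R(\nu,u,\nu,v)
\]
defines something like a Riemannian metric on $\Prob(D)$. We use it to measure maps into $\Prob(D)$ that are harmonic in the ordinary linear sense. Since the metric depends on $\nu$, integration by parts creates error terms. The symmetries of $R$ reduce them to a single quartic term, and (ii) gives that term the sign it would have for a nonpositively curved target.

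\textbf{Lattices of rank one.}
Our main application settles the case left open by \cite{DM}.

\begin{ltheorem}\label{thm:B}
Let $\Gamma$ be a lattice, cocompact or not, in a real algebraic group locally isomorphic to $\Sp(n,1)$, $n\geq2$, or to $\Ff$. Then every action of $\Gamma$ on a dendrite is elementary.
\end{ltheorem}

These are the only simple groups of rank one with property (T) \cite{BHV}. Combining Theorem \ref{thm:B} with \cite[Theorem 1.1]{DM}, we see that \emph{no Kazhdan lattice in a simple algebraic group over a local field acts non-elementarily on a dendrite}. The statement fails for $\mathrm{SO}(n,1)$ and $\mathrm{SU}(2,1)$, which contain lattices mapping onto nonabelian free groups.

\textbf{K\"ahler groups.}
Gromov and Schoen showed that non-elementary actions of K\"ahler groups on simplicial trees come from Riemann surfaces \cite{GS}. This persists for topological actions. A non-elementary action on a dendrite has a unique minimal nonempty closed invariant subset, which we call its \emph{minimal set}.

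\begin{ltheorem}\label{thm:C}
Let $N$ be a compact connected K\"ahler manifold, and let $\pi_1(N)$ act non-elementarily on a dendrite. Then there is a surjective holomorphic map $f:N\to\Sigma$ with connected fibers onto a compact hyperbolic $2$-orbifold, such that the action on the minimal set factors through
\[
f_*:\pi_1(N)\to\pi_1^{\mathrm{orb}}(\Sigma).
\]
\end{ltheorem}

As usual, the orbifold structure records the multiplicities of the fibers. The theorem applies in particular to torsion-free cocompact lattices of $\mathrm{PU}(n,1)$. For instance, a fake projective plane has $b_2=1$ and does not map onto a curve, so its fundamental group has only elementary actions.

\textbf{Groups with expanding links.}
The Bochner method has a combinatorial counterpart, due to Garland \cite{Garl}, which yields the spectral criterion for property (T) \cite{BS,Zuk}. For a finite connected graph, let $\lambda_1$ be the least positive eigenvalue of its normalized Laplacian. The \emph{link} of a finite presentation $\langle S\,|\,\mathcal R\rangle$ with relators of length three is the graph on $S\sqcup S^{-1}$ having edges $\{a^{-1},b\}$, $\{b^{-1},c\}$, $\{c^{-1},a\}$ for each relator $abc$.

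\begin{ltheorem}\label{thm:D}
Assume that $\Gamma$ satisfies one of the following conditions.
\begin{enumerate}
\item It acts properly and cocompactly on a connected, locally finite simplicial $2$-complex whose vertex links are connected and have $\lambda_1>1/2$.
\item It has a finite presentation with relators of length three whose link is connected and has $\lambda_1>1/2$.
\end{enumerate}
Then every action of a finite index subgroup of $\Gamma$ on a dendrite is elementary.
\end{ltheorem}

This covers random groups in the triangular model at densities above $1/3$. To our knowledge, Theorems \ref{thm:B} and \ref{thm:D} give the first non-elementary hyperbolic groups none of whose finite index subgroups acts non-elementarily on a dendrite.

\textbf{Related work and open questions.}
Several ingredients are borrowed. Equivariant harmonic families of measures go back to Furstenberg and Garnett \cite{Garn}. The linear algebra in our Bochner formula is that of \cite{Mat,Siu,Cor,MSY}. The passage from proper pluriharmonic functions to compact leaves follows a pattern familiar from \cite{NR,DG}, and Section \ref{S:Zuk} is modeled on the argument for isometric actions in \cite{IN}. When $D$ is an interval, $R$ is the kernel of the sign covariance of Bergsma and Dassios \cite{BD}. The wedge products in Theorem \ref{thm:A} are a form of the tripod cocycle of \cite{MS,DM}.

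We do not decide the question of Duchesne and Monod for arbitrary Kazhdan groups. Our proof of Theorem \ref{thm:C} also uses compactness, which leaves the following question.

\begin{lproblem}
Does Theorem \ref{thm:C} extend to smooth quasi-projective varieties, with $\Sigma$ allowed to have punctures?
\end{lproblem}

\section{Cotlar identities and curvature}

\textbf{Dendrites.}
We use the following standard facts, see \cite[Chapter X]{Nad} and \cite[Section 2]{DM}.
\begin{itemize}
\item If $C\subseteq D$ is closed, then $D\setminus C$ has countably many components, all of them open. Two points lie in a common component iff the arc joining them avoids $C$.
\item Only countably many points are \emph{branch points}, that is, have three or more branches. Some countable set meets every nondegenerate arc.
\item The arc $[a,b]$ depends continuously on $(a,b)$, so $k$ is a Borel function. Arcs that meet pairwise have a common point. Two disjoint arcs are joined by a nondegenerate \emph{bridge}, contained in every arc from one to the other.
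\item The set $[a,b]\cap[a,c]\cap[b,c]$ is a single point $\pi_{ab}(c)$. The map $\pi_{ab}:D\to[a,b]$ is a continuous retraction, constant on each component of $D\setminus[a,b]$.
\end{itemize}

On the dynamical side we need two results of Duchesne and Monod.

\begin{proposition}[{\cite[Proposition 3.2, Lemma 4.1, Theorem 1.8]{DM}}]\label{prp:DM}
Let $\Gamma$ act on a dendrite $D$.
\begin{enumerate}
\item The action is elementary iff it preserves a possibly degenerate arc, iff it preserves a probability measure.
\item A non-elementary action has a unique minimal set $L$, and $L$ is a boundary in Furstenberg's sense. That is, the weak$^*$ closure of every $\Gamma$-orbit in $\Prob(L)$ contains $\delta_a$ for all $a\in L$.
\end{enumerate}
\end{proposition}

\textbf{A Cotlar identity for four points.}
Put $s(a,b,c,d)=1$ if the six arcs between $a,b,c,d$ have a common point, and $s(a,b,c,d)=0$ otherwise.

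\begin{lemma}\label{lem:four}
For all $a,b,c,d\in D$,
\begin{equation}\label{eq:four}
k(a,b\,|\,c,d)+k(a,c\,|\,b,d)+k(a,d\,|\,b,c)+s(a,b,c,d)=1.
\end{equation}
\end{lemma}

\begin{proof}
The first three terms all vanish iff the six arcs meet pairwise, that is, iff $s=1$. It remains to exclude that two of them equal $1$, say the first two. Choosing distinct interior points $p,q$ of the two corresponding bridges, we would get
\[
m_p(a)=m_p(b)\neq m_p(c)=m_p(d),\qquad m_q(a)=m_q(c)\neq m_q(b)=m_q(d).
\]
Then $m_p\neq m_p(q)$ on one of the pairs $\{a,b\},\{c,d\}$, and $m_q\neq m_q(p)$ on one of the pairs $\{a,c\},\{b,d\}$. These two pairs share a point, at which \eqref{eq:Cotlar} fails.
\end{proof}

If $D$ is an interval and $a,b,c<d$ are distinct, then $4k(a,b\,|\,c,d)=(1+\sgn(c-a))(1+\sgn(c-b))$, and \eqref{eq:four} is exactly \eqref{eq:classical}. In general, \eqref{eq:four} expresses $R$ as a sum of squares.

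\begin{lemma}\label{lem:squares}
For $a,b\in D$ and $u\in\M_0$,
\begin{equation}\label{eq:squares}
R(\delta_a,u,\delta_b,u)=\sum_{B}u(B)^2+\frac12\sum_{t\in[a,b]}u\big(\pi_{ab}^{-1}(t)\big)^2,
\end{equation}
where $B$ runs over the components of $D\setminus[a,b]$.
\end{lemma}

\begin{proof}
Write $\pi=\pi_{ab}$. We first check that
\[
k(a,b\,|\,c,d)+s(a,b,c,d)=\one_{\{\pi(c)=\pi(d)\}}.
\]
If $\pi(c)\neq\pi(d)$, both terms vanish. If $\pi(c)=\pi(d)=t$, then $t$ lies on the five arcs other than $[c,d]$, and $[c,d]$ can meet $[a,b]$ only at $t$. So exactly one term equals $1$.

Now integrate \eqref{eq:four} against $du(c)\,du(d)$. The right side gives $0$, and the two middle terms have the same integral $J$. Hence
\[
2J=-\iint\one_{\{\pi(c)=\pi(d)\}}\,du(c)\,du(d)=-\sum_tu(\pi^{-1}(t))^2.
\]
The integral of $k(a,b\,|\,c,d)$ is $I=\sum_Bu(B)^2$, and $R(\delta_a,u,\delta_b,u)=I-J$ by definition.
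\end{proof}

\begin{lemma}\label{lem:nondeg}
Let $a\in D$, $\nu\in\Prob(D)$ and $u\in\M_0$ with $u\ll\nu$. If $R(\delta_a,u,\nu,u)=0$, then $u=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:squares}, there is a $\nu$-conull Borel set $G$ such that $u_b=(\pi_{ab})_*u$ has no atoms for $b\in G$. For $c\in D$ consider the closed set $D_c=\{z:c\in[a,z]\}$, and let $U(c)=u(D_c)$. If $c\in[a,b]$, then $D_c=\pi_{ab}^{-1}([c,b])$, so $U(c)=u_b([c,b])$. Taking $c=b$ shows that $U$ vanishes on $G$.

Fix $b\in G$. The measure $u_b$ differs from $u|_{[a,b]}$ by a purely atomic measure. It is therefore the nonatomic part of $u|_{[a,b]}$, and in particular $u_b\ll\nu$. Thus, for $c\in[a,b]$,
\[
U(c)^2=(u_b\otimes u_b)\big([c,b]\times[c,b]\big)=2\int_{[c,b]}U\,du_b=0.
\]
If $c$ lies on no arc $[a,b]$ with $b\in G$, then $D_c\cap G=\emptyset$ and again $U(c)=0$.

So $u$ vanishes on every $D_c$, including $D_a=D$. Any two of these sets are nested or disjoint. They generate the Borel $\sigma$-algebra, because those indexed by a countable set meeting every nondegenerate arc already separate points. The $\pi$-$\lambda$ theorem gives $u=0$.
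\end{proof}

\textbf{The sign of the curvature.}
The second half of Theorem \ref{thm:A} is a computation of Euler characteristics.

\begin{proof}[Proof (of Theorem \ref{thm:A})]
The function $k$ is symmetric within each pair and under exchange of the pairs. This gives at once
\[
R(a,b,c,d)=-R(b,a,c,d)=R(c,d,a,b),
\]
as well as $R(a,b,c,d)+R(b,c,a,d)+R(c,a,b,d)=0$. Point (i) follows from Lemmas \ref{lem:squares} and \ref{lem:nondeg}, integrating in $a$ and $b$.

For (ii), let $\omega_p(u_1,\dots,u_4)$ denote the summand at $p$. Consider first measures $v_i=\delta_{a_i}-\delta_{b_i}$. Let $T$ be the finite tree spanned by the eight points $a_i,b_i$. Take as its vertex set $V$ these points together with the branch points of $T$, so that $|V|\leq14$. Let $E$ contain one interior point of each edge. If $p\notin V$, the eight points lie in at most two branches at $p$. The vectors $H_pv_i$ are then supported on two fixed coordinates and have coordinate sum zero. Hence they are collinear, and
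\begin{equation}\label{eq:offV}
\omega_p(v_1,\dots,v_4)=0\qquad\text{for }p\notin V.
\end{equation}
For $a,b,c,d\in V$, the set $[a,b]\cap[c,d]$ is empty or a subtree of $T$, so its Euler characteristic is $1-k(a,b\,|\,c,d)$. Put $\epsilon_p=1$ on $V$ and $\epsilon_p=-1$ on $E$. Since $\one_{\{p\in[a,b]\}}=1-\langle m_p(a),m_p(b)\rangle$, we obtain
\[
1-k(a,b\,|\,c,d)=\sum_{p\in V\cup E}\epsilon_p\big(1-\langle m_p(a),m_p(b)\rangle\big)\big(1-\langle m_p(c),m_p(d)\rangle\big).
\]
Integration against four measures of mass zero kills each term that misses a variable. Therefore
\[
k(v_1,v_3\,|\,v_2,v_4)=-\sum_{p\in V\cup E}\epsilon_p\langle H_pv_1,H_pv_3\rangle\langle H_pv_2,H_pv_4\rangle.
\]
Subtract the same formula with $v_3$ and $v_4$ exchanged. By \eqref{eq:offV}, the result is (ii) for $v_1,\dots,v_4$.

In general we may assume, after scaling, that $u_i=\alpha_i-\beta_i$ with $\alpha_i,\beta_i\in\Prob(D)$. Let $Z$ be the countable set consisting of the branch points of $D$ and the atoms of these eight measures. Collinearity gives $\omega_p(u_1,\dots,u_4)=0$ for $p\notin Z$, as above. Choose $a_i,b_i$ independently with laws $\alpha_i,\beta_i$. Almost surely, no two of these points coincide outside $Z$. In that event, for every $p\notin Z$ one of the pairs $(v_1,v_2)$, $(v_3,v_4)$ does not charge $p$, and its wedge product at $p$ vanishes. So almost surely
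\[
R(v_1,\dots,v_4)=-\sum_{p\in Z}\omega_p(v_1,\dots,v_4).
\]
At most $14$ terms are nonzero, and each has modulus at most $4$. Taking expectations proves (ii), with absolute convergence.
\end{proof}

From now on we write $\Omega(u,v)=(H_pu\wedge H_pv)_{p\in D}$ for $u,v\in\M_0$. This is a vector in the Hilbert space $\bigoplus_p\Lambda^2\ell_2(\B_p)$, and Theorem \ref{thm:A}(ii) reads
\begin{equation}\label{eq:Omega}
R(u_1,u_2,u_3,u_4)=-\langle\Omega(u_1,u_2),\Omega(u_3,u_4)\rangle.
\end{equation}

\section{Harmonic measures and Bochner formulas}

In this section $X$ is a complete connected Riemannian manifold whose isometry group acts cocompactly. The group $\Gamma$ acts on $X$ freely, properly and isometrically, and $N=\Gamma\backslash X$ has finite volume. We fix an action of $\Gamma$ on a dendrite $D$.

\textbf{Harmonic measures.}
The next lemma is standard, compare \cite{Garn}. We include it because we need smoothness for the total variation norm.

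\begin{lemma}\label{lem:harmonic}
Let $L\subseteq D$ be nonempty, closed and invariant. There is an equivariant map $\nu:X\to\Prob(L)$ with the following properties.
\begin{enumerate}
\item It is smooth as a map into $\M$, each of its covariant derivatives is bounded, and $\Delta\nu=0$.
\item At every $x\in X$, its derivatives of positive order belong to $\M_0$ and are absolutely continuous with respect to $\nu_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equivariant measurable maps $X\to\Prob(L)$ form a weak$^*$ compact convex subset of $L_1(X;C(L))^*$. It is nonempty, as one sees by using a Borel fundamental domain. Since $X$ has bounded geometry, its heat kernel has total mass one. The heat operators thus act on this set as commuting, continuous affine maps, and the Markov--Kakutani theorem gives a fixed point $\nu$. We choose the representative obtained by integrating $\nu$ against the heat kernel, which is defined and equivariant everywhere.

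For $\varphi\in C(L)$, the function $x\mapsto\nu_x(\varphi)$ is harmonic and bounded by $\|\varphi\|_\infty$. Interior elliptic estimates give $|\nabla^r\nu(\varphi)|\leq C_r\|\varphi\|_\infty$ on $X$ for every $r$. These bounds are uniform in $\varphi$, so Taylor's formula yields (i). Consequently $x\mapsto\nu_x(E)$ is a nonnegative harmonic function for each Borel set $E$. If it vanishes at one point, it vanishes identically. This and $\nu_x(D)=1$ give (ii).
\end{proof}

Fix such a map $\nu$, and put $h_B(x)=\nu_x(B)$ for each branch $B$. Subscripts $i,j,k,l$ will denote covariant derivatives in an orthonormal frame, and repeated indices are summed.

\textbf{The Bochner formula.}
We identify $2$-forms with skew-symmetric endomorphisms, and use the inner product $\langle A,A'\rangle=\tr(A^tA')$ on endomorphisms. Let $\kk\subseteq\mathfrak{so}(TX)$ be a parallel subbundle containing the holonomy algebra. With $A$ running over an orthonormal basis of $\kk^\perp$, define
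\[
Q_{ijkl}=\sum_AA_{ij}A_{kl},\qquad q(h)=Q_{ijkl}h_{ik}h_{jl}=\sum_A\langle A,hAh\rangle
\]
for symmetric endomorphisms $h$. The tensor $Q$ is parallel, and $Q_{ijkl}=-Q_{jikl}=Q_{klij}$. We assume that $\Gamma$ preserves $\kk$.

\begin{proposition}\label{prp:Bochner}
We have
\begin{equation}\label{eq:Bochner}
\int_NQ_{ijkl}\langle\nu_{ik},\nu_{jl}\rangle_\nu=\frac12\int_N\sum_A\big\|A_{ij}\,\Omega(\nu_i,\nu_j)\big\|^2.
\end{equation}
If $q\leq0$ on traceless symmetric endomorphisms, then the following hold.
\begin{enumerate}
\item $q(\nabla^2\nu(\varphi))=0$ for every bounded real Borel function $\varphi$ on $D$.
\item $dh_B\wedge dh_{B'}$ is a section of $\kk$ whenever $B,B'$ are branches at the same point.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S_{ik}=Q_{ijkl}\nu_{jl}$. The symmetries of $Q$ and of the Hessian give $S_{ik}=S_{ki}$. The curvature tensor of $X$ lies in $\kk\otimes\kk$, so its contraction with $A_{ij}$ vanishes for $A\in\kk^\perp$. By the Ricci identity,
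\[
\nabla_iS_{ik}=\tfrac12Q_{ijkl}(\nabla_i\nabla_j-\nabla_j\nabla_i)\nu_l=0.
\]
Consider the $\Gamma$-invariant vector fields
\[
V_i=R(\nu,\nu_k,\nu,S_{ik}),\qquad W_i=Q_{ijkl}R(\nu,\nu_j,\nu_k,\nu_l).
\]
The product rule gives
\[
\dv V=R(\nu_i,\nu_k,\nu,S_{ik})+R(\nu,\nu_{ik},\nu,S_{ik})+R(\nu,\nu_k,\nu_i,S_{ik}),
\]
and the first term vanishes because $S$ is symmetric. Similarly,
\[
\dv W=Q_{ijkl}\big[R(\nu_i,\nu_j,\nu_k,\nu_l)+R(\nu,\nu_{ij},\nu_k,\nu_l)+R(\nu,\nu_j,\nu_{ik},\nu_l)+R(\nu,\nu_j,\nu_k,\nu_{il})\big].
\]
Here the second term vanishes because $Q$ is antisymmetric in $i,j$. The last two terms are equal, as one sees by exchanging $k$ and $l$. Since $Q_{ijkl}\nu_{il}=-S_{jk}$, their sum is $-2R(\nu,\nu_j,\nu_k,S_{jk})$. Therefore
\[
\dv\big(V+\tfrac12W\big)=Q_{ijkl}\langle\nu_{ik},\nu_{jl}\rangle_\nu+\tfrac12Q_{ijkl}R(\nu_i,\nu_j,\nu_k,\nu_l).
\]
The field $V+\frac12W$ and its divergence are bounded, hence integrable on the complete manifold $N$. By Gaffney's form of the Stokes theorem \cite{Gaf}, the divergence has integral zero. Now \eqref{eq:Omega} gives \eqref{eq:Bochner}.

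Assume that $q\leq0$ on traceless symmetric endomorphisms, and fix $x\in X$. By Theorem \ref{thm:A}(i) and Lemma \ref{lem:harmonic}(ii), the form $\langle\cdot,\cdot\rangle_{\nu_x}$ is positive definite on the span of the measures $\nu_{ij}(x)$. In an orthonormal basis $(e_\alpha)$ of this span, write $\nu_{ij}=\sum_\alpha h^\alpha_{ij}e_\alpha$. Each $h^\alpha$ is symmetric, and it is traceless because $\Delta\nu=0$. The integrand on the left of \eqref{eq:Bochner} is thus $\sum_\alpha q(h^\alpha)\leq0$.

Both integrands are continuous, so both vanish everywhere. The zero set of a semidefinite form is a linear subspace, and $\nabla^2\nu(\varphi)=\sum_\alpha e_\alpha(\varphi)h^\alpha$. This proves (i). The coordinate of $\Omega(\nu_i,\nu_j)$ along $\delta_B\wedge\delta_{B'}$ is $(dh_B\wedge dh_{B'})_{ij}$. This $2$-form is therefore orthogonal to $\kk^\perp$, which proves (ii).
\end{proof}

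To compute $q$ we will use that, for any matrix $Y$, the map $A\mapsto YAY^t$ on skew-symmetric matrices has trace $\frac12((\tr Y)^2-\tr Y^2)$. Let $h$ be symmetric and traceless, and let $J$ be an orthogonal complex structure. Taking $Y=h$ and $Y=Jh$ gives
\begin{equation}\label{eq:traces}
\tr\big(A\mapsto hAh\big)=-\tfrac12|h|^2,\qquad \tr\big(A\mapsto JhAhJ^t\big)=\tfrac12\langle h,JhJ^t\rangle.
\end{equation}

\section{Lattices of \texorpdfstring{$\Sp(n,1)$ and $\Ff$}{Sp(n,1) and F4(-20)}}

The quaternionic hyperbolic space has holonomy algebra $\mathfrak{sp}(n)\oplus\mathfrak{sp}(1)\subseteq\mathfrak{so}(4n)$. The Cayley hyperbolic plane has holonomy algebra $\mathfrak{spin}(9)\subseteq\mathfrak{so}(16)$. The following estimate is a form of the one behind \cite{Cor,MSY}.

\begin{lemma}\label{lem:algebra}
Let $h$ be symmetric and traceless.
\begin{enumerate}
\item If $\kk=\mathfrak{sp}(n)\oplus\mathfrak{sp}(1)$, then $q(h)\leq-\frac{n-1}{4n}|h|^2$.
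\item If $\kk=\mathfrak{spin}(9)$, then $q(h)\leq-\frac14|h|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a space $\mathfrak a$ of skew-symmetric matrices, let $t(\mathfrak a)$ be the sum of $\langle A,hAh\rangle$ over an orthonormal basis of $\mathfrak a$. By \eqref{eq:traces}, $q(h)=-\frac12|h|^2-t(\kk)$.

For (i), let $J_1,J_2,J_3$ be the standard complex structures spanning $\mathfrak{sp}(1)$, and put $\sigma=\sum_a\langle h,J_ahJ_a^t\rangle$. The map $Y\mapsto\frac14(Y+\sum_aJ_aYJ_a^t)$ is the orthogonal projection onto the commutant of the $J_a$. Its positivity gives $\sigma\geq-|h|^2$. On skew-symmetric matrices it is the projection onto $\mathfrak{sp}(n)$, so \eqref{eq:traces} gives $t(\mathfrak{sp}(n))=\frac18(\sigma-|h|^2)$. As $|J_a|^2=4n$, we also have $t(\mathfrak{sp}(1))=\sigma/(4n)$. Hence
\[
q(h)=-\frac38|h|^2-\Big(\frac18+\frac1{4n}\Big)\sigma\leq-\frac{n-1}{4n}|h|^2.
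\]

For (ii), the spin representation is given by nine anticommuting symmetric involutions $P_1,\dots,P_9$ of $\RR^{16}$. The matrices $\frac14P_aP_b$, $a<b$, form an orthonormal basis of $\mathfrak{spin}(9)$. Thus
\[
t(\kk)=\tfrac1{16}\langle h,\Theta h\rangle,\qquad\text{where }\ \Theta Y=\sum_{a<b}(P_aP_b)^t\,Y\,P_aP_b.
\]
The $256$ products $P_I=\prod_{a\in I}P_a$ with $|I|\leq4$ form an orthogonal basis of all $16\times16$ matrices. Now $P_aP_b$ anticommutes with $P_I$ if exactly one of $a,b$ belongs to $I$, and commutes with it otherwise. So $\Theta P_I=\big(36-2|I|(9-|I|)\big)P_I$, and all eigenvalues of $\Theta$ are at least $-4$. It follows that $t(\kk)\geq-\frac14|h|^2$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:B})]
By Proposition \ref{prp:DM}(i) we need an invariant probability measure. It suffices to find one for a finite index subgroup and average. By Selberg's lemma we may thus assume that $\Gamma$ is torsion-free, so that it acts freely on the associated symmetric space $X$.

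Take $\nu$ as in Lemma \ref{lem:harmonic}, with $L=D$, and let $\kk$ be the holonomy bundle. By Lemma \ref{lem:algebra}, $q$ is negative definite on traceless symmetric endomorphisms. Proposition \ref{prp:Bochner}(i) gives $\nabla^2\nu(\varphi)=0$ for each $\varphi\in C(D)$. The bounded function $\nu(\varphi)$ is then affine along complete geodesics, hence constant. So $\nu$ is a constant equivariant map, and its value is an invariant measure.
\end{proof}

\begin{remark}
Theorem \ref{thm:B} also applies to actions by homeomorphisms on an $\RR$-tree $T$. Passing to the subtree spanned by an orbit, we may assume that $T$ is separable. The union $\widehat T$ of the completion and the boundary of $T$ is a dendrite for the topology generated by the branches \cite{CHL}. The points of $\widehat T\setminus T$ correspond to the increasing unions of arcs from a base point that lie in no arc of $T$. So $\widehat T$ and its topology depend only on the arcs of $T$, and the action extends to $\widehat T$. It therefore preserves a point or a pair of points of $\widehat T$.
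\end{remark}

\section{K\"ahler groups}

Let $N$ be a compact connected K\"ahler manifold with universal cover $X$, and let $\Gamma=\pi_1(N)$ act non-elementarily on $D$ with minimal set $L$. Take $\nu:X\to\Prob(L)$ as in Lemma \ref{lem:harmonic}.

\textbf{Pluriharmonicity.}
Let $\kk$ be the bundle of real $(1,1)$-forms. The projection onto $\kk^\perp$ is $A\mapsto\frac12(A-JAJ^t)$. For $h$ symmetric and traceless, \eqref{eq:traces} gives
\[
q(h)=-\tfrac14\big(|h|^2+\langle h,JhJ^t\rangle\big)=-\tfrac18|h+JhJ^t|^2.
\]
Thus Proposition \ref{prp:Bochner} says that, for all bounded Borel $\varphi$ and all branches $B,B'$ at a common point,
\begin{equation}\label{eq:pluri}
\partial\bar\partial\,\nu(\varphi)=0,\qquad \partial h_B\wedge\partial h_{B'}=0.
\end{equation}

\textbf{Compact leaves from tripods.}
The smallest subdendrite containing $L$ is invariant, so it is neither a point nor an arc. Hence there is a point $p$ with three distinct branches $B_1,B_2,B_3$ that meet $L$. Write $h_i=h_{B_i}$. By Proposition \ref{prp:DM}(ii) and the openness of the branches, $\sup_Xh_i=1$ for each $i$. In particular $h_i>0$ everywhere.

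Let $\Lambda\subseteq\Gamma$ be the subgroup preserving each $B_i$. It fixes $p$, and the functions $h_i$ descend to $N'=\Lambda\backslash X$.

\begin{lemma}\label{lem:leaves}
There is a nonempty open subset of $N'$ on which $(h_1,h_2)$ is a smooth fiber bundle over a disc, whose fibers $Y_t$ are compact connected complex hypersurfaces.
\end{lemma}

\begin{proof}
Let $F=h_1h_2h_3$. A triple in $B_1\times B_2\times B_3$ determines $p$ and the three branches. The translates of this set by the elements of $\Gamma/\Lambda$ are therefore pairwise disjoint. Evaluating $\nu_x^{\otimes3}$ on them gives
\[
\sum_{\gamma\in\Gamma/\Lambda}F(\gamma^{-1}x)\leq1,\qquad\text{and hence}\qquad\int_{N'}F\leq\mathrm{vol}(N).
\]
Since $F$ is Lipschitz and $N'$ covers a compact manifold, the sets $\{F\geq c\}\subseteq N'$ are compact for $c>0$.

Next, $dh_1\wedge dh_2$ is not identically zero. Otherwise, near a point where $dh_1\neq0$, we could write $h_2=\psi(h_1)$, and harmonicity would force $\psi''=0$. By analyticity, $(h_1,h_2)$ would map $X$ into a line. But $\sup h_i=1$ for each $i$ and $h_1+h_2+h_3\leq1$, so the closure of the image contains $(1,0)$, $(0,1)$ and $(0,0)$.

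By Sard's theorem, $(h_1,h_2)$ has a nonempty regular fiber in $N'$. Let $Y$ be one of its components. At any regular point, \eqref{eq:pluri} shows that $\partial h_2$ and $\partial h_3$ are multiples of $\partial h_1\neq0$. By counting dimensions, the tangent space to the fiber is the complex hyperplane $\ker\partial h_1$, and $dh_3$ vanishes on it. Thus $Y$ is a closed complex hypersurface on which $F$ is a positive constant, so $Y$ is compact. A submersion is a trivial bundle near a compact component of a fiber, which finishes the proof.
\end{proof}

So far we control only three branches. The positivity in Theorem \ref{thm:A}(i), now with $\mu=\delta_p$, extends this control to the whole measure.

\begin{lemma}\label{lem:constant}
The map $\nu$ is constant on each component $\widetilde Y_t$ of the preimage of $Y_t$ in $X$.
\end{lemma}

\begin{proof}
By \eqref{eq:pluri}, the restriction of $\nu$ to the K\"ahler manifold $\widetilde Y_t$ is harmonic. With indices now tangent to $\widetilde Y_t$, consider the vector field $\theta_i=R(\delta_p,\nu,\nu,\nu_i)$. It descends to $Y_t$ because $\Lambda$ fixes $p$, and
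\[
\dv\theta=R(\delta_p,\nu_i,\nu,\nu_i)+R(\delta_p,\nu,\nu_i,\nu_i)+R(\delta_p,\nu,\nu,\nu_{ii})=R(\delta_p,\nu_i,\nu,\nu_i).
\]
The integral over the closed manifold $Y_t$ is zero. Since $\nu_i\ll\nu$, Theorem \ref{thm:A}(i) forces $\nu_i=0$.
\end{proof}

\textbf{The fibration.}
We quote two facts from complex geometry.
\begin{itemize}
\item Three pairwise disjoint connected hypersurfaces of $N$ whose classes in $H^2(N;\RR)$ are proportional are mapped to points by a surjective holomorphic map $f:N\to\Sigma$ with connected fibers onto a compact Riemann surface. This is due to Totaro in the projective case \cite{Tot} and to Pereira in general \cite{Per}.
\item For such a map, $f_*:\Gamma\to\pi_1^{\mathrm{orb}}(\Sigma)$ is onto, and its kernel is the image of the fundamental group of a smooth fiber \cite{CKO}.
\end{itemize}

\begin{proof}[Proof (of Theorem \ref{thm:C})]
Assume first that $\dim_{\mathbb C}N\geq2$. The forms $\partial\nu(\varphi)$, for real $\varphi\in C(D)$, are closed and holomorphic by \eqref{eq:pluri}. By Lemma \ref{lem:constant} they vanish on the hypersurfaces $\widetilde Y_t$, which fill an open set. Their pairwise wedge products vanish on that set, and hence on $X$. On the open set where $d\nu\neq0$, they therefore define a $\Gamma$-invariant holomorphic foliation of codimension one. This foliation descends to an open subset of $N$.

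The image $Z_t$ of $Y_t$ in $N$ is a compact leaf. So the $Z_t$ are smooth connected hypersurfaces, and any two are equal or disjoint. They fill an open set, so infinitely many are distinct. Their classes are proportional, because the $Y_t$ are homologous in $N'$ and $Y_t\to Z_t$ is a finite covering. The first fact above gives $f:N\to\Sigma$ mapping some $Z_{t_0}$ to a point.

For $t$ near $t_0$, the set $f(Z_t)$ lies in a coordinate disc, so it is a point by the maximum principle. These leaves still fill an open set. One of them, $Z_t$, is therefore contained in a smooth fiber of $f$, and by connectedness it is the whole fiber. By the second fact, the normal subgroup $K=\ker f_*$ preserves $\widetilde Y_t$. By Lemma \ref{lem:constant}, it fixes the measure $\nu_x$ for $x\in\widetilde Y_t$.

The set of $K$-fixed points in $\Prob(L)$ is thus nonempty, closed and $\Gamma$-invariant. By Proposition \ref{prp:DM}(ii) it contains every Dirac mass, so $K$ acts trivially on $L$. If $\dim_{\mathbb C}N=1$, we take $f$ to be the identity. In both cases $\pi_1^{\mathrm{orb}}(\Sigma)$ acts on $L$ with no invariant probability measure. It is therefore nonamenable, and $\Sigma$ is hyperbolic.
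\end{proof}

\section{Groups with expanding links}\label{S:Zuk}

\textbf{Triangles of measures.}
Write $|u|_\nu^2=\langle u,u\rangle_\nu$. For $\alpha,\beta\in\Prob(D)$ put
\[
e(\alpha,\beta)=R(\alpha,\beta,\alpha,\beta)=|\alpha-\beta|^2_\alpha=|\alpha-\beta|_\beta^2.
\]
A segment thus has the same length when seen from either endpoint. The discrete form of Proposition \ref{prp:Bochner} compares this with the length seen from a third point.

\begin{lemma}\label{lem:triangle}
For all $\alpha,\beta,\gamma\in\Prob(D)$,
\[
|\beta-\gamma|_\alpha^2+|\gamma-\alpha|^2_\beta+|\alpha-\beta|^2_\gamma
=e(\alpha,\beta)+e(\beta,\gamma)+e(\gamma,\alpha)-\|\Omega(\beta-\alpha,\gamma-\alpha)\|^2.
\]
\end{lemma}

\begin{proof}
By its symmetries, $R$ defines a quadratic form $\rho$ on the algebraic exterior square of $\M$, with $\rho(u\wedge v)=R(u,v,u,v)$. Let $A=\alpha\wedge\beta$, $B=\beta\wedge\gamma$ and $C=\gamma\wedge\alpha$. Since $\alpha\wedge(\beta-\gamma)=C+A$, and similarly for the other two terms, the left side equals
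\[
\rho(C+A)+\rho(A+B)+\rho(B+C)=\rho(A)+\rho(B)+\rho(C)+\rho(A+B+C).
\]
Finally $A+B+C=(\beta-\alpha)\wedge(\gamma-\alpha)$, and we apply \eqref{eq:Omega}.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:D})]
We encode both hypotheses by a $\Gamma$-set $V$ and an invariant symmetric weight $w:V^3\to[0,\infty)$. In case (i), $V$ is the vertex set and $w$ is the indicator function of the ordered triangles. In case (ii), $V=\Gamma$ and $w(x,y,z)$ counts the ways of writing $(x,y,z)$ as a permutation of $(g,ga,gab)$, with $g\in\Gamma$ and $abc$ a relator.

In both cases $\Gamma$ has finite stabilizers and finitely many orbits in $V$, and each $w(x,\cdot,\cdot)$ is nonzero and finitely supported. Call $x,y$ adjacent if $w(x,y,z)>0$ for some $z$. The resulting graph is connected. The spectral hypothesis gives $\lambda>1/2$ such that, for every $x$ and every map $\varphi$ from $V$ to a space with a positive semidefinite inner product,
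\begin{equation}\label{eq:Poincare}
\sum_{y,z}w(x,y,z)|\varphi(y)-\varphi(z)|^2\geq2\lambda\sum_{y,z}w(x,y,z)|\varphi(y)-P\varphi(x)|^2,
\end{equation}
where
\[
P\varphi(x)=\frac{\sum_{y,z}w(x,y,z)\varphi(y)}{\sum_{y,z}w(x,y,z)}.
\]
All these properties pass to finite index subgroups, and we will use no others. So it is enough to treat an action of $\Gamma$ itself on a dendrite $D$.

The equivariant maps $V\to\Prob(D)$ form a compact convex set, which is nonempty because the stabilizers are finite. The operator $P$ is a continuous affine self-map of this set, so it has a fixed point $\nu$. For an invariant function $F$ on $V^3$ put
\[
\mathcal S(F)=\sum_{x\in\Gamma\backslash V}\frac1{|\Gamma_x|}\sum_{y,z}w(x,y,z)F(x,y,z)=\sum_{t\in\Gamma\backslash V^3}\frac{w(t)}{|\Gamma_t|}F(t).
\]
The second expression shows that $\mathcal S(F)$ is unchanged when the variables of $F$ are permuted. Let $\mathcal E=\mathcal S\big(e(\nu_x,\nu_y)\big)$. Apply \eqref{eq:Poincare} at each $x$ to the map $y\mapsto\nu_y-\nu_x$, with the seminorm $|\cdot|_{\nu_x}$. Then average over cyclic permutations of $(x,y,z)$ and use Lemma \ref{lem:triangle}. We get
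\[
2\lambda\,\mathcal E\leq\mathcal S\big(|\nu_y-\nu_z|^2_{\nu_x}\big)\leq\mathcal E.
\]
Hence $\mathcal E=0$, and $|\nu_y-\nu_x|_{\nu_x}=0$ whenever $x,y$ are adjacent. For such a pair, $P\nu=\nu$ implies $\nu_y\ll\nu_x$, so $\nu_y=\nu_x$ by Theorem \ref{thm:A}(i). By connectedness $\nu$ is constant. Its value is an invariant measure, and Proposition \ref{prp:DM}(i) concludes the proof.
\end{proof}

\textbf{Examples: Buildings and random groups.}
The links of an $\widetilde A_2$-building of order $q\geq2$ have $\lambda_1=1-\sqrt q/(q+1)>1/2$. Theorem \ref{thm:D} therefore applies to all cocompact lattices in these buildings, whether linear or not.

A random group in the triangular model at density $1/3<d<1/2$ is, with probability tending to one, non-elementary hyperbolic and a quotient of a group as in Theorem \ref{thm:D}(ii) \cite{Zuk,KK}. The conclusion of the theorem passes to quotients, so all of its finite index subgroups have only elementary actions on dendrites.

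\textbf{Examples: The threshold $1/2$.}
Let $\Gamma=\mathbb F_2\times\ZZ$, with $\mathbb F_2$ free on $a,b$. Consider the complex with vertex set $\Gamma$ and triangles
\[
\{(g,n),(g,n+1),(gs,n+1)\},\qquad\{(g,n),(gs,n),(gs,n+1)\},\qquad s\in\{a,b\}.
\]
Each link consists of two vertices joined by four paths of length three. The simple random walk on this graph has eigenvalues $\pm1$ and $\pm1/2$, so $\lambda_1=1/2$. Yet $\Gamma$ acts non-elementarily on the end compactification of the Cayley tree of $\mathbb F_2$. The strict inequality in Theorem \ref{thm:D} is therefore necessary.

\end{document}
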